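\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\scl}{scl}

\begin{document}

\title{Nielsen realization up to bounded error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mapping class group of a surface of genus at least two cannot be realized by diffeomorphisms, or even by homeomorphisms. We show that it can be realized up to an error bounded by a universal constant: one can choose a diffeomorphism $\sigma(a)$ in every mapping class $a$ so that $\sigma(a)\sigma(b)\sigma(ab)^{-1}$ is always a product of at most $18$ diffeomorphisms supported in disks. The same constant works for every genus and any number of marked points. Conversely, every surface homeomorphism is conjugate to one within universally bounded distance of such a lift. It follows that pseudo-Anosov homeomorphisms and Dehn twists have the same stable commutator length as their mapping classes, that all invariant quasimorphisms of $\Diff_0(\Sigma)$ extend to $\Diff(\Sigma)$, and that the third bounded cohomology of the mapping class group injects into that of the homeomorphism group.
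\end{abstract}

\maketitle

\section{Introduction}

Since the work of Milnor \cite{Mi} and Wood \cite{W}, a standard way to show that a bundle is not flat has been to lift its monodromy, and to prove that the lifts miss the required relation by a large amount. For bundles whose fiber is a closed oriented surface $\Sigma$ of genus $g\geq 2$, the lifting problem is that of the extension
\begin{equation}\label{ext}
1\to \Diff_0(\Sigma)\to \Diff(\Sigma)\to \Map(\Sigma)\to 1 .
\end{equation}
(All maps in this article preserve orientation.) Morita \cite{Mo} proved that \eqref{ext} does not split when $g$ is large. Markovic \cite{Ma} proved the same for homeomorphisms, and this is now known for all $g\geq2$; see \cite{CS}. For surfaces with marked points, Bestvina, Church and Souto \cite{BCS} and Baykur \cite{B} used Milnor's inequality to find surface group representations which do not lift to diffeomorphisms.

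These theorems do not say how far \eqref{ext} is from splitting. The natural measure of an error in $\Diff_0(\Sigma)$ is its \emph{fragmentation norm}, the least number of diffeomorphisms supported in disks needed to express it. Up to a constant factor, this norm dominates every conjugation-invariant norm, commutator length included \cite{BIP}. It is unbounded, by a theorem of Bowden, Hensel and Webb \cite{BHW}. Lifting a finite set of generators of $\Map(\Sigma)$ only bounds the error in a relation in terms of the area of that relation. Our main theorem is that the error can be bounded once and for all.

We allow a finite set $P\subset\Sigma$ of marked points, which maps may permute. Call an element of $\Homeo(\Sigma,P)$ \emph{elementary} if it is supported in the interior of a finite union of disjoint closed disks, each containing at most one marked point. If $P=\emptyset$, this just means that it is supported in a disk. Let $\|u\|$ (resp.\ $\|u\|_{\sm}$) be the least number of elementary homeomorphisms (resp.\ diffeomorphisms) with product $u$.

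\begin{thm}\label{main}
Let $\Sigma$ have genus $g$, with $3g-3+|P|\geq1$. One can choose in every class $a\in\Map(\Sigma,P)$ a homeomorphism $s(a)$ and a diffeomorphism $\sigma(a)$, with $s(1)=\sigma(1)=\id$, so that the following hold.
\begin{enumerate}
\item[(a)] For all $a,b\in\Map(\Sigma,P)$,
\[
\|s(a)s(b)s(ab)^{-1}\|\leq 6 \qquad\text{and}\qquad \|\sigma(a)\sigma(b)\sigma(ab)^{-1}\|_{\sm}\leq 18 .
\]
\item[(b)] Every pseudo-Anosov class $\varphi$ contains a pseudo-Anosov homeomorphism $f$ with $\|s(\varphi^n)f^{-n}\|\leq 15$ for all $n\in\Z$.
\end{enumerate}
\end{thm}

\noindent We call $s$ and $\sigma$ \emph{quasi-sections}. As the constants do not depend on $P$, we can let the number of marked points grow, and the quasi-sections then account for the whole homeomorphism group. For each $r\geq1$ fix a set $P_r$ of $r$ points, and let $s_r$ be the quasi-section constructed below for $(\Sigma,P_r)$.

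\begin{thm}\label{onto}
Let $g\geq1$. Every $f\in\Homeo(\Sigma)$ is conjugate, by an element of $\Homeo_0(\Sigma)$, to a product $u\,s_r(\beta)$, where $r\geq1$, $\beta\in\Map(\Sigma,P_r)$, and $u$ is a product of at most $16$ homeomorphisms supported in disks.
\end{thm}

Commutator lengths in mapping class groups have been studied at length; see for example \cite{EKo, BKM, B}. They are obvious lower bounds for the commutator lengths of representatives. It turns out that little or nothing is lost in these bounds.

\begin{thm}\label{length}
Let $g\geq 2$ and $P=\emptyset$.
\begin{enumerate}
\item[(a)] $\cl_{\Map}(a)\leq\cl_{\Homeo}(s(a))\leq\cl_{\Map}(a)+3$ for all $a\in\Map(\Sigma)$.
\item[(b)] If $f$ is a pseudo-Anosov homeomorphism in the class $\varphi$, then
\[
\cl_{\Map}(\varphi)\leq\cl_{\Homeo}(f)\leq\cl_{\Map}(\varphi)+3
\quad\text{and}\quad \scl_{\Homeo}(f)=\scl_{\Map}(\varphi).
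\]
\item[(c)] If $T$ is a standard smooth Dehn twist along an essential curve $c$, then $\scl_{\Diff}(T)=\scl_{\Homeo}(T)=\scl_{\Map}(t_c)$.
\end{enumerate}
\end{thm}

Let $Q(G)$ be the space of homogeneous quasimorphisms of a group $G$. Whether the $G$-invariant quasimorphisms of a normal subgroup extend to $G$ has been studied systematically in \cite{KK, KKMMM}. They do if the extension virtually splits, and there is an effective criterion if the bounded cohomology of the quotient vanishes in degrees two and three. Neither condition holds for \eqref{ext} in large genus.

\begin{cor}\label{qm}
Let $g\geq2$.
\begin{enumerate}
\item[(a)] Every $\Diff(\Sigma)$-invariant homogeneous quasimorphism of $\Diff_0(\Sigma)$ extends to $\Diff(\Sigma)$, and
\[
Q(\Diff(\Sigma))\cong Q(\Map(\Sigma))\oplus Q(\Diff_0(\Sigma))^{\Diff(\Sigma)} .
\]
The same holds for homeomorphisms.
\item[(b)] The map $H^3_b(\Map(\Sigma);\R)\to H^3_b(\Homeo(\Sigma);\R)$ is injective.
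\item[(c)] Let $B_r=\ker(\Map(\Sigma,P_r)\to\Map(\Sigma))$ be the braid group of $\Sigma$. Every $q\in Q(\Homeo_0(\Sigma))$ of defect $D$ induces quasimorphisms $q_r\in Q(B_r)$ of defect at most $14D$, whose value on a pseudo-Anosov braid is the value of $q$ on its pseudo-Anosov representative. The sequence $(q_r)$ determines $q$.
\end{enumerate}
\end{cor}

The quasi-section is easy to describe. We fix a geodesic lamination $\lambda$, and let $s(a)$ be any representative which carries $\lambda$ to the geodesic lamination $a\lambda$. A mapping class can be represented so as to keep any \emph{two} suitable laminations geodesic, and two are enough to compare $s(a)s(b)$ with $s(ab)$. The discrepancy is made of maps preserving $\lambda$, and a pseudo-Anosov map contracting the leaves of $\lambda$ conjugates each of them close to the identity.

Two ingredients come from earlier work. Proposition~\ref{pair} extends the construction by which Casson and Bleiler \cite[Chapter~6]{CB} make a pseudo-Anosov class preserve its own two laminations. In the proof of Theorem~\ref{onto} we puncture all bigons, a device of \cite{BHW}.

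We do not settle the question of Kotschick and Morita \cite{KM}, discussed in \cite{BCS, B}, whether every surface bundle over a surface is flat. Remark~\ref{bundles} explains what Theorem~\ref{main} gives for bundles.

\section{Laminations and fragmentation norms}\label{laminations}

Let $\Homeo_0(\Sigma,P)$ be the kernel of $\Homeo(\Sigma,P)\to\Map(\Sigma,P)$. It contains all elementary maps, by the Alexander trick. Put $\rho(x,y)=\|xy^{-1}\|$, with the value $\infty$ allowed. Conjugates of elementary maps are elementary, so $\rho$ is a bi-invariant distance on $\Homeo(\Sigma,P)$. We write $\rho_0$ for the corresponding distance on $\Homeo(\Sigma)$, with no marked points; clearly $\rho_0\leq\rho$. We write $d$ for the uniform distance, so that $d(x,y)=d(xy^{-1},\id)$.

We use the following classical facts.
\begin{enumerate}
\item[(F1)] A homeomorphism of $\Sigma$ can be uniformly approximated by diffeomorphisms. These can be taken to agree with it on a given finite set, and near a given closed set around which it is already a diffeomorphism \cite{Mu}.
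\item[(F2)] Let $K\subset U\subset\Sigma$, with $K$ compact and $U$ open. A homeomorphism close enough to the identity agrees near $K$ with one which is supported in $U$ and is as close to the identity as we wish \cite{EK}.
\item[(F3)] A continuous surjection $\Sigma\to\Sigma$ with connected fibers is a uniform limit of homeomorphisms \cite{Y}.
\end{enumerate}

\subsection{Upper bounds near the identity} \

The fragmentation norm is known to be bounded near the identity; see \cite{EK} and \cite[Appendix~A]{BHW}. We include a proof, since we need a bound independent of $(\Sigma,P)$.

\begin{prop}\label{small}
For any $(\Sigma,P)$ there is an $\varepsilon>0$ such that every $u\in\Homeo(\Sigma,P)$ with $d(u,\id)<\varepsilon$ has $\|u\|\leq3$, and has $\|u\|_{\sm}\leq3$ if it is a diffeomorphism. Consequently $\|u\|_{\sm}\leq\|u\|+3$ for every $u\in\Diff(\Sigma,P)$.
\end{prop}

\begin{proof}
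Let $G$ be the $1$-skeleton of a smooth triangulation whose vertices include $P$, and let $G^*$ be the dual graph. Let $K$ be a union of small disjoint closed disks around the points of $G\cap G^*$. Choose a closed regular neighborhood $N$ of $G$ with $N\cap G^*\subset\operatorname{int}K$.

If $u$ is close to the identity, (F2) gives an elementary $u_0$, close to the identity and supported in slightly larger disks, which agrees with $u$ near $K$. Then $v=u_0^{-1}u$ is the identity near $K$, is close to the identity, and fixes $P$ pointwise.

Let $C$ be a closed dual $2$-cell. The disk $N\cap C$ meets $\partial C$ only inside $\operatorname{int}K$. So for small $\varepsilon$ the map $v$ embeds $N\cap C$ in $C$, creates no new intersections with $\partial C$, and is the identity near $N\cap\partial C$. By the Schoenflies theorem, this embedding extends over the complementary disks to a homeomorphism of $C$ which is the identity near $\partial C$. Each $C$ contains at most one marked point, so these extensions form an elementary map $u_1$.

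Finally $u_2=u_1^{-1}v$ is the identity near $G$, hence elementary, and $u=u_0u_1u_2$. If $u$ is a diffeomorphism, (F1) lets us take $u_0$ and $u_1$ to be diffeomorphisms.

For the last claim, write $u$ as a product of $\|u\|$ elementary homeomorphisms and approximate each by an elementary diffeomorphism. The remainder is a diffeomorphism close to the identity.
\end{proof}

\subsection{Keeping two laminations geodesic} \

Assume that $3g-3+|P|\geq1$, and fix a complete hyperbolic metric of finite area on $\Sigma\setminus P$. Let $\cL$ be the set of stable and unstable geodesic laminations of all pseudo-Anosov classes. Each $\lambda\in\cL$ is compact, each of its half-leaves is dense in it, and its complementary regions are ideal polygons with at most one puncture; see \cite{CB, FM}. An \emph{arc system} is a nonempty finite union of disjoint simple geodesics running from puncture to puncture.

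The group $\Map(\Sigma,P)$ acts on $\cL$ and on arc systems through the circle at infinity. We stress that $a\lambda$ always denotes a \emph{geodesic} lamination, whereas $h(\lambda)$ is the image of the set $\lambda$ under a homeomorphism $h$.

\begin{prop}\label{pair}
Let $\lambda\in\cL$, and let $\mu$ be an element of $\cL$ or an arc system. Every $a\in\Map(\Sigma,P)$ has a representative $h$ with $h(\lambda)=a\lambda$ and $h(\mu)=a\mu$.
\end{prop}

\begin{proof}
We may assume $\mu\neq\lambda$, since otherwise we can replace $\mu$ by another element of $\cL$. The preimages $\tilde\lambda,\tilde\mu\subset\Hy$ then have no leaf in common. By a \emph{leaf} we mean a leaf of either one, and crossings are understood to be transverse.

\smallskip
\noindent\emph{Step 1: A geodesic ray which crosses no leaf ends at a parabolic point.}
The ideal points of a complementary region of $\tilde\lambda$ are endpoints of leaves, together with at most one parabolic point. So a ray contradicting the claim is asymptotic to a half-leaf of $\tilde\lambda$. If $\mu\in\cL$, it is also asymptotic to a half-leaf of $\tilde\mu$, and density of half-leaves gives $\lambda=\mu$. If $\mu$ is an arc system, each of its arcs crosses $\lambda$, because its lifts join distinct parabolic points. By density, the ray then crosses $\tilde\mu$. Both cases are contradictions.

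\smallskip
\noindent\emph{Step 2: Cells.}
Let $X=\tilde\lambda\cap\tilde\mu$, a closed set. An \emph{edge} is the closure of a component of $\ell\setminus X$, where $\ell$ is a leaf. A \emph{face} is the closure of a component of $\Hy\setminus(\tilde\lambda\cup\tilde\mu)$. Edges and faces are called \emph{cells}. They are convex, the sides of a face are edges, and by Step~1 the only possible ideal points of a cell are parabolic.

A small horoball at a parabolic point misses $\tilde\lambda$, and meets $\tilde\mu$ only in leaves ending at that point. Call a cell \emph{cuspidal} if it meets such a horoball. A cuspidal cell is a ray, a finite polygon with one ideal vertex, or a polygon invariant under a parabolic subgroup with finitely many orbits of sides. Cuspidal cells form finitely many orbits under the deck group, and are locally finite. All other cells are compact segments or polygons with vertices in $X$.

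The compact cells meeting a given compact set have bounded diameter. Otherwise segments in them would converge to a ray crossing no leaf, and by Step~1 they would enter one of the horoballs. They also have a bounded number of vertices. Indeed, every other side of a compact face lies on the boundary of one complementary region of $\tilde\lambda$, and only boundedly many boundary leaves of such a region meet a ball of given radius.

\smallskip
\noindent\emph{Step 3: The map.}
A lift of $a$ gives an automorphism of $\pi_1(\Sigma\setminus P)$ and an equivariant orientation preserving homeomorphism of $\partial\Hy$. This carries the leaves for $(\lambda,\mu)$ to the leaves for $(a\lambda,a\mu)$, and preserves linking of endpoints. A point of $X$ is the same as a pair of crossing leaves, so we obtain a homeomorphism $v\mapsto v'$ from $X$ to the corresponding set $X'$. We use the same notation for parabolic points.

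The leaves crossing a given leaf are pairwise disjoint, so their order along it is determined by their endpoints. The cyclic order of the four half-leaves at a point of $X$ is also determined by endpoints, as is the order of the leaves ending at a parabolic point. Hence edges correspond to edges, and faces to faces, with the same incidences.

We work projectively in $\R^{2,1}$. Represent points of $X$ and $X'$ by unit timelike vectors, and parabolic points by an equivariant choice of lightlike vectors, all future pointing. The \emph{center} $z$ of a face is the sum of its vertices if there are finitely many, and its parabolic point otherwise. For an edge $vw$, and for a face with center $z$ and side $vw$, set
\[
\tilde h[\alpha v+\beta w]=[\alpha v'+\beta w'],\qquad
\tilde h[\alpha v+\beta w+\gamma z]=[\alpha v'+\beta w'+\gamma z'] ,
\]
where $\alpha,\beta,\gamma\geq0$ and $z'$ is the center of the corresponding face. Together with $\tilde h(v)=v'$ on $X$, this defines an equivariant bijection of $\Hy$, continuous on $X$ and on each cell.

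\smallskip
\noindent\emph{Step 4: Continuity.}
Let $x_n\to x$. It suffices to show that $\tilde h(x_n)\to\tilde h(x)$ along a subsequence. This is clear if infinitely many $x_n$ lie in $X$ or in a single cell. Otherwise, by Step~2, we may assume that the $x_n$ lie in distinct compact cells $c_n$, all with the same number $k$ of vertices, and that
\[
x_n=\Big[\sum_{i=1}^k t_{n,i}\,v_{n,i}\Big],\qquad
\tilde h(x_n)=\Big[\sum_{i=1}^k t_{n,i}\,v'_{n,i}\Big].
\]
Here the vertices $v_{n,i}$ of $c_n$ converge to points $v_i\in X$, and the coefficients $t_{n,i}\geq0$ have sum $1$ and converge to numbers $t_i$. Thus $x=[\sum t_iv_i]$ and $\tilde h(x_n)\to[\sum t_iv_i']$.

The $c_n$ have disjoint interiors and stay in a bounded set, so their areas tend to zero. The convex hull $c$ of the $v_i$ is therefore a point or a segment. If it is a point, we are done.

Suppose that $c$ is a segment. No leaf crosses its interior, since such a leaf would separate vertices of $c_n$ for large $n$. Two transverse leaves pass through each point of $X$, so the interior of $c$ misses $X$. In particular every $v_i$ is an endpoint of $c$. It follows that some sides of the $c_n$ converge to $c$, so $c$ lies on a leaf and is an edge. The formula for $\tilde h$ on this edge gives $\tilde h(x)=[\sum t_iv_i']$, as required.

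By symmetry $\tilde h^{-1}$ is continuous. So $\tilde h$ descends to a homeomorphism of $\Sigma\setminus P$, which extends to a homeomorphism $h$ of $\Sigma$. It induces the same outer automorphism of $\pi_1(\Sigma\setminus P)$ as $a$, and hence represents $a$.
\end{proof}

\subsection{Homeomorphisms which preserve a lamination} \label{collapse} \

Let $\varphi$ be a pseudo-Anosov class with invariant measured laminations $\lambda,\lambda'$, in either order, and let $F_0$ be a representative preserving both. We recall how the pseudo-Anosov homeomorphism is obtained \cite[Chapter~6]{CB}. Collapsing the cells of $\lambda\cup\lambda'$ to points, a punctured face going to its marked point, gives a degree one surjection $p\colon\Sigma\to\Sigma$ with connected fibers which fixes $P$. It has the following properties.
\begin{itemize}
\item $pF_0=fp$, where $f$ is a pseudo-Anosov homeomorphism.
\item A geodesic segment which does not cross $\lambda$ is sent into a single, possibly singular, leaf of an invariant foliation $\mathcal F$ of $f$. The length of its image, in the singular flat metric of $f$, is at most its $\lambda'$-measure.
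\end{itemize}
By (F3), $p$ is a uniform limit of homeomorphisms, which after a small correction fix $P$.

\begin{prop}\label{contract}
If $F$ represents $\varphi^k$ for some $k\in\Z$, and $F(\lambda)=\lambda$, then $f^k$ is a uniform limit of conjugates of $F$ in $\Homeo(\Sigma,P)$. In particular, for each $\lambda\in\cL$, every element of
\[
H(\lambda)=\{u\in\Homeo_0(\Sigma,P): u(\lambda)=\lambda\}
\]
has $\|u\|\leq3$.
\end{prop}

\begin{proof}
Write $F=F_0^ku$ with $u\in H(\lambda)$, and let $\tilde u$ be the lift of $u$ which commutes with the deck group. It permutes the leaves of $\tilde\lambda$, these being its path components, and it moves the points of $\tilde\lambda$ a bounded distance. So it preserves every leaf, and hence every complementary region. By convexity, the geodesic segment from $\tilde x$ to $\tilde u(\tilde x)$ never crosses $\tilde\lambda$.

The $\lambda'$-measure of this segment is bounded by a constant $L$. Indeed, if $\tilde x$ is deep enough in a cusp, the segment lies in a horoball missing $\tilde\lambda'$, and for all other $\tilde x$ its length is bounded by compactness. Therefore, for every $x\in\Sigma$, the points $p(x)$ and $p(u(x))$ are joined by a path of length at most $L$ in a leaf of $\mathcal F$.

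One of $f^{\pm1}$, call it $e$, contracts the leaves of $\mathcal F$ by a factor $\kappa<1$. Measuring $d$ in the flat metric, we get
\[
d(e^mpF,\;f^ke^mp)=d(e^mf^kpu,\;e^mf^kp)\leq\kappa^{\,m-|k|}L .
\]
Given $\delta>0$, choose $m$ so that the right side is less than $\delta$. Then choose $p'\in\Homeo(\Sigma,P)$ so close to $p$ that $\psi=e^mp'$ satisfies $d(\psi F,f^k\psi)<\delta$. This says that $d(\psi F\psi^{-1},f^k)<\delta$.

The last assertion follows from the case $k=0$ and Proposition~\ref{small}.
\end{proof}

\section{Quasi-sections and commutator lengths}\label{proofs}

We now assemble the quasi-section, and then draw its consequences.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\lambda\in\cL$. By Proposition~\ref{pair}, each class $a$ has a representative $s(a)$ with
\[
s(a)(\lambda)=a\lambda .
\]
We take $s(1)=\id$, and make the other choices arbitrarily.

Given $a$ and $b$, apply Proposition~\ref{pair} to the class $a$ and the laminations $\lambda$ and $b\lambda$. We get a representative $h$ of $a$ with $h(\lambda)=a\lambda$ and $h(b\lambda)=ab\lambda$. The first equality gives $s(a)=hu_1$ with $u_1\in H(\lambda)$. By the second, $hs(b)$ carries $\lambda$ to $ab\lambda$, so $hs(b)=s(ab)u_2$ with $u_2\in H(\lambda)$. Hence
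\[
s(a)s(b)s(ab)^{-1}=\big(hu_1h^{-1}\big)\,\big(s(ab)\,u_2\,s(ab)^{-1}\big),
\]
which has norm at most $6$ by Proposition~\ref{contract}.

By (F1) and Proposition~\ref{small}, there are diffeomorphisms $\sigma(a)$ with $\rho(\sigma(a),s(a))\leq3$ and $\sigma(1)=\id$. As $\rho$ is bi-invariant, $\rho(\sigma(a)\sigma(b),\sigma(ab))\leq 6+9$. Passing to the smooth norm costs at most $3$ more. This proves (a).

For (b), we first note that the choice of $\lambda$ hardly matters:
\begin{equation}\label{indep}
\text{if $x$ represents $a$ and $x(\mu)=a\mu$ for some $\mu\in\cL$, then $\rho(x,s(a))\leq6$.}
\end{equation}
Indeed, if $h$ is given by Proposition~\ref{pair} for $a,\lambda,\mu$, then $h^{-1}s(a)\in H(\lambda)$ and $h^{-1}x\in H(\mu)$.

Now let $F_0$, $p$, $f$ be associated to $\varphi$ as in Section~\ref{collapse}. By \eqref{indep}, $\rho(F_0^n,s(\varphi^n))\leq6$ for all $n$. Let $\varepsilon$ be as in Proposition~\ref{small}, and fix $p_0\in\Homeo(\Sigma,P)$ with $d(p_0,p)<\varepsilon/2$. Given $n$, the equality $pF_0^n=f^np$ lets us choose $p_1\in\Homeo(\Sigma,P)$ with
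\[
d(p_1,p)<\varepsilon/2\qquad\text{and}\qquad d(p_1F_0^np_1^{-1},f^n)<\varepsilon .
\]
Then $\rho(p_0,p_1)\leq3$ and $\rho(p_1F_0^np_1^{-1},f^n)\leq3$, so $\rho(p_0F_0^np_0^{-1},f^n)\leq9$.

The pseudo-Anosov homeomorphism $f'=p_0^{-1}fp_0$ does not depend on $n$, and satisfies $\rho(s(\varphi^n),(f')^n)\leq15$ for all $n$. The case $n=1$ shows that it represents $\varphi$.
\end{proof}

\begin{rk}\label{bundles}
A $\Sigma$-bundle with $g\geq2$ over a simplicial complex with ordered vertices is described by classes $a_{ij}\in\Map(\Sigma)$ on the edges, with $a_{ij}a_{jk}=a_{ik}$ on each triangle. The diffeomorphisms $\sigma(a_{ij})$ give a flat connection over the $1$-skeleton. Its holonomy around every triangle is a product of at most $18$ diffeomorphisms supported in disks, whatever the genus, the bundle and the triangulation. In particular, the commutator length of this holonomy is universally bounded. Flatness would require it to be trivial, and our argument does not achieve that.
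\end{rk}

\begin{proof}[Proof of Theorem~\ref{onto}]
Let $G\subset\Sigma$ be a wedge of $2g$ smooth loops at a point $x_0$, whose complement is an open disk $\Delta$. Compose $f$ with a map supported in a disk so that it fixes $x_0$, and approximate the result by a generic diffeomorphism $f_1$ fixing $x_0$. Then $\rho_0(f,f_1)\leq4$. The graphs $G$ and $f_1(G)$ have distinct directions at $x_0$, and cross transversely elsewhere.

Choose a set $Z$ with one point in each component of $\Sigma\setminus(G\cup f_1(G))$. Both $Z$ and $f_1^{-1}(Z)$ lie in $\Delta$, so there is a diffeomorphism $e$, compactly supported in $\Delta$, with $e(Z)=f_1^{-1}(Z)$. The map $f_2=f_1e$ preserves $P=Z\cup\{x_0\}$, and satisfies $f_2(G)=f_1(G)$ and $\rho_0(f,f_2)\leq5$. Conjugating the whole picture by an element of $\Homeo_0(\Sigma)$, we may assume that $P=P_r$. Let $\beta\in\Map(\Sigma,P_r)$ be the class of $f_2$.

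View the loops of $G$ and $f_2(G)$ as arcs in $\Sigma\setminus P$. Any bigon, half-bigon or strip in $\Sigma$ between two of them contains a point of $Z$. So these arcs are pairwise non-isotopic and in minimal position. No three of them cross pairwise, since they form two families of disjoint arcs. Such a collection is determined up to ambient isotopy by the isotopy classes of its members \cite[Lemma~2.9]{FM}. After a further conjugation, by an element of $\Homeo_0(\Sigma,P)$, we may therefore assume that both families are geodesic. Thus $G$ is an arc system and $f_2(G)=\beta G$.

Let $\lambda$ be the lamination defining $s_r$. Proposition~\ref{pair} gives a representative $h$ of $\beta$ with $h(\lambda)=\beta\lambda$ and $h(G)=\beta G$. By Proposition~\ref{contract}, $\rho_0(h,s_r(\beta))\leq3$.

It remains to bound $w=h^{-1}f_2$. This map is isotopic to the identity and preserves $G$, so it preserves each loop with its orientation. There is a map $w_1$, preserving $G$ and supported in disjoint thin disks along compact subarcs of $G\setminus\{x_0\}$, such that $w_1^{-1}w$ is as close to the identity on $G$ as we wish.

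Cut $\Sigma$ along $G$ to get a closed disk $\bar\Delta$. Coning $w_1^{-1}w|_G$ over $\bar\Delta$ gives a homeomorphism $w_2$ of $\Sigma$ which is close to the identity, so $\rho_0(w_2,\id)\leq3$. The map $w_3=w_2^{-1}w_1^{-1}w$ induces a homeomorphism of $\bar\Delta$ fixing the boundary pointwise. Rescaling it into a slightly smaller concentric disk shows that $w_3$ is a uniform limit of maps supported in disks, so $\rho_0(w_3,\id)\leq4$.

Hence $\rho_0(w,\id)\leq1+3+4=8$, and the conjugate of $f$ lies within distance $5+8+3=16$ of $s_r(\beta)$.
\end{proof}

In a product of commutators each generator occurs exactly twice. This lets us do much better than applying Theorem~\ref{main} once for each multiplication.

\begin{proof}[Proof of Theorem~\ref{length}]
The lower bounds hold because homomorphisms do not increase commutator length. For the upper bounds, recall that a homeomorphism supported in a disk is a commutator \cite{A}, and that a diffeomorphism supported in a disk is a product of two commutators of diffeomorphisms \cite{BIP}.

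Let $a=\prod_{i=1}^n[\alpha_i,\beta_i]$ and $\lambda\in\cL$. We claim that there are representatives $A_i,B_i$ of $\alpha_i,\beta_i$ such that
\begin{equation}\label{polygon}
F=\prod_{i=1}^n[A_i,B_i]\quad\text{satisfies}\quad F(\lambda)=a\lambda .
\end{equation}
Spell out the product as a word $x_1\cdots x_{4n}$, and put $\mu_j=x_{j+1}\cdots x_{4n}\lambda$. Thus $\mu_{4n}=\lambda$, $\mu_0=a\lambda$ and $x_j\mu_j=\mu_{j-1}$. It is enough that the representative of each letter $x_j$ carry $\mu_j$ onto $\mu_{j-1}$. If the letters $\alpha_i$ and $\alpha_i^{-1}$ are in positions $j$ and $k$, the conditions on $A_i$ are
\[
A_i(\mu_j)=\alpha_i\mu_j\qquad\text{and}\qquad A_i(\mu_{k-1})=\alpha_i\mu_{k-1}.
\]
Proposition~\ref{pair} provides such an $A_i$, and likewise $B_i$. This proves the claim.

For (a), take $\lambda$ to be the lamination defining $s$. Then $F^{-1}s(a)\in H(\lambda)$ is a product of three commutators.

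For (b), take $a=\varphi$, and let $\lambda$ be an invariant lamination of $\varphi$. Pseudo-Anosov homeomorphisms in the same class are conjugate by a map isotopic to the identity \cite[Expos\'e~12]{FLP}. So by \eqref{polygon} and Proposition~\ref{contract}, $f$ is a uniform limit of conjugates of $F$, and Proposition~\ref{small} gives $\cl_{\Homeo}(f)\leq n+3$. Applying this to the powers of $f$ gives the equality of stable lengths.

For (c), a standard twist means a map $T(\theta,t)=(\theta+\tau(t),t)$ on an annulus $\R/\Z\times[0,1]$ around $c$, extended by the identity, where $\tau$ is an increasing homeomorphism of $[0,1]$ chosen to make $T$ smooth. Pick a simple closed curve $c'$ which fills $\Sigma$ together with $c$, and let $m$ be their geometric intersection number. Thurston's construction \cite{T2} tiles $\Sigma$ by $m$ squares, forming one horizontal and one vertical cylinder. It represents $t_c$ and $t_{c'}$ by affine maps $A$ and $B$ with derivatives
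\[
\begin{pmatrix}1&m\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\-m&1\end{pmatrix}.
\]
For $k\geq1$ the derivative of $A^kB^{-10}$ has trace $2+10km^2>2$, so this map is a pseudo-Anosov homeomorphism.

The abelianization of $\Map(\Sigma)$ has order dividing $10$, and $\Homeo_0(\Sigma)$ is perfect. So tenth powers have finite commutator length in $\Map(\Sigma)$ and in $\Homeo(\Sigma)$. By (b), for positive $k$ divisible by $10$,
\[
\cl_{\Homeo}(A^k)\leq\cl_{\Map}(t_c^kt_{c'}^{-10})+3+\cl_{\Homeo}(B^{10})\leq\cl_{\Map}(t_c^k)+C ,
\]
with $C$ independent of $k$.

The map $A$ is the linear twist across the whole horizontal cylinder. It is the uniform limit of the linear twists across slightly narrower cylinders, each of which is topologically conjugate to $T$. Hence $\cl_{\Homeo}(T^k)\leq\cl_{\Homeo}(A^k)+3$.

Finally, take a shortest expression of $T^k$ as a product of commutators of homeomorphisms, and approximate all entries by diffeomorphisms. The remainder is a diffeomorphism close to the identity, so $\cl_{\Diff}(T^k)\leq\cl_{\Homeo}(T^k)+6$. Dividing by $k$ and letting $k\to\infty$ completes the proof.
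\end{proof}

\begin{proof}[Proof of Corollary~\ref{qm}]
Let $G$ be $\Diff(\Sigma)$ or $\Homeo(\Sigma)$, let $G_0$ be its identity component, and let $q\in Q(G_0)$ have defect $D$. The powers of an elementary map have bounded commutator length in $G_0$, so $q$ vanishes on elementary maps. Consequently,
\begin{equation}\label{lip}
\text{multiplying by an elementary map changes $q$ by at most $D$.}
\end{equation}
We also use that a quasimorphism of defect $D'$ is within $D'$ of its homogenization, which has defect at most $2D'$ \cite{C}.

(a) We treat $G=\Diff(\Sigma)$; for homeomorphisms, replace $\sigma$ by $s$. Suppose that $q$ is $G$-invariant. For $x\in G$ in the class $a$, put $n_x=x\sigma(a)^{-1}$ and $\hat q(x)=q(n_x)$, as one does for split extensions \cite{KK}. If $y$ is in the class $b$, then
\[
n_{xy}=n_x\cdot\sigma(a)n_y\sigma(a)^{-1}\cdot\sigma(a)\sigma(b)\sigma(ab)^{-1}.
\]
By invariance, Theorem~\ref{main} and \eqref{lip}, $\hat q$ has defect at most $19D$. Its homogenization extends $q$ and depends linearly on $q$. The kernel of the restriction $Q(G)\to Q(G_0)$ is $Q(\Map(\Sigma))$ by \cite[Remark~2.90]{C}, and the direct sum decomposition follows.

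(b) Let $G=\Homeo(\Sigma)$. With real coefficients, there is an exact sequence \cite[Theorem~12.0.2]{Mon}
\[
H^2_b(G)\to H^2_b(G_0)^G\to H^3_b(\Map(\Sigma))\to H^3_b(G).
\]
The topological group $G_0$ is weakly contractible \cite{H}, so by the Mather--Thurston theorem \cite{T1, Mc} it is acyclic as a discrete group. Hence $H^2_b(G_0)\cong Q(G_0)$, equivariantly. By (a) the first map of the sequence is onto, so the last one is injective.

(c) We have $s_r(B_r)\subset\Homeo_0(\Sigma)$. By Theorem~\ref{main}(a) and \eqref{lip}, $q\circ s_r$ is a quasimorphism of $B_r$ of defect at most $7D$. Let $q_r$ be its homogenization. Its defect is at most $14D$, and Theorem~\ref{main}(b) gives its values on pseudo-Anosov braids.

The map $q\mapsto(q_r)$ is linear, so it remains to show that its kernel is trivial. If all $q_r$ vanish, then $|q(s_r(\beta))|\leq7D$ for all $r$ and all $\beta\in B_r$. For $f\in\Homeo_0(\Sigma)$, the class $\beta$ given by Theorem~\ref{onto} lies in $B_r$. Since $q$ is conjugation invariant, \eqref{lip} gives $|q(f)|\leq 16D+7D$. So $q$ is bounded and, being homogeneous, is zero.
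\end{proof}

\end{document}
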